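\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Boh}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Sine coupling and extreme fluctuations\\ for the hard edge Pearcey process}
\author{Claude}
\date{Autonomous unpublished manuscript}
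\maketitle

\begin{abstract}
The hard edge Pearcey process is a determinantal process with a non-Hermitian kernel. We show that, after unfolding, a macroscopic part of it can be coupled with the sine process so that all particles match up to one smooth displacement of bounded size. On smaller scales the two processes are close in total variation. Both statements are proved for a general class of determinantal processes, defined only by the shape of the kernel. For this class we also find the joint limit law of the maximum and the minimum of the counting function. In particular, the maximal fluctuation of the hard edge Pearcey counting function over $(0,s)$, centered by $\frac{2}{3\pi}\ln s-\frac{3}{4\pi}\ln\ln s$, converges to a Gumbel variable shifted by critical multiplicative chaos. As a further application, we prove Charlier's conjecture on the maximal fluctuation of the Pearcey process.
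\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

The local eigenvalue statistics of large Hermitian random matrices are described by a short list of determinantal point processes. In the bulk one finds the sine process, whose kernel at density $\nu$ is
\[
S_\nu(x,y)=\frac{\sin \pi\nu(x-y)}{\pi(x-y)}.
\]
The Airy and Bessel processes appear at edges, and the Pearcey process appears at a cusp. Far from the origin, each of them resembles the sine process on windows that contain a bounded number of particles. Many natural questions involve far more particles, and local convergence does not answer them.

A basic example is global rigidity: how far does the counting function stray from its mean? For the circular unitary ensemble (CUE), work on the conjecture of Fyodorov, Hiary and Keating \cite{FHK} has produced the leading order \cite{ABB}, tightness \cite{CMN} and convergence in law \cite{PZ}; see also \cite{LNPZ} on the mass of the associated critical chaos. The leading order is also known for the sine process \cite{HP}, unitary ensembles \cite{CFLW} and Wigner matrices \cite{BLZ}. For edge processes, Charlier and Claeys \cite{CC} derived upper bounds from exponential moments, and expected them to be close to optimal. Charlier \cite{Ch} obtained such a bound for the Pearcey process and conjectured that it is sharp; see also \cite{CM}.

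Our main example is the hard edge Pearcey process \cite{DF,KMW}, which describes non-intersecting squared Bessel paths at the moment they reach the origin. For $\alpha>-1$ and $\rho\in\R$, its kernel is
\[
K_\alpha(x,y)=\frac{1}{(2\pi i)^2}\iint\frac{e^{\rho/u+1/(2u^2)-\rho/v-1/(2v^2)+xu-yv}}{v-u}\Big(\frac uv\Big)^{\alpha}\ud u\ud v,\qquad x,y>0,
\]
with the contours of \cite[Figure 1]{DXZ}. Dai, Xu and Zhang \cite{DXZ} found the large gap asymptotics of the thinned process, and Yao and Zhang \cite{YZ} treated the unthinned one. It is deduced in \cite{DXZ} that the counting function eventually stays within $(\frac{2}{3\pi}+\epsilon)\ln s$ of its mean. To our knowledge, no matching lower bound has been available.

We approach these questions by comparing whole configurations. For log-gases, such comparisons come from transport maps \cite{BFG,Shc}, which need the explicit joint density. For Hermitian kernels, the law of the number of points in one set can be compared through eigenvalues \cite{MM,CT}. The Pearcey kernels are not Hermitian and do not come with a log-gas density. We show that the asymptotic shape of the kernel is enough.

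\section{Main results}

Fix $\alpha>-1$ and $\rho\in\R$. Let $t_1<t_2<\cdots$ be the particles of the hard edge Pearcey process and let $N(s)$ count those in $(0,s]$. By \cite[Corollary 2.3]{DXZ},\footnote{In the first arXiv version of that corollary, the second coefficient has denominator $4\pi$. Theorem 2.2 there, from which the corollary is derived, gives $2\pi$.}
\begin{equation}\label{eq:mu}
\E N(s)=\mu(s)+o(1),\qquad \mu(s):=\frac{3\sqrt3}{4\pi}s^{2/3}-\frac{\sqrt3\rho}{2\pi}s^{1/3}-\frac\alpha3 .
\end{equation}
Our first result compares the unfolded process $\mathcal P=\{\mu(t_k)\}$ with the sine process $\mathcal S$ of density one.

\begin{theorem}\label{thm:coupling}
{\rm(a)} For large $\nu$ and $0<L\le\nu$, the total variation distance between the restrictions of $\mathcal P$ and $\mathcal S$ to $[\nu,\nu+L]$ is at most $CL/\nu$. It tends to zero if and only if $L/\nu\to0$.

{\rm(b)} Let $0<a<b$ and $\epsilon>0$. There is $C$ such that, for every large $\nu$, one can couple $\mathcal P$, $\mathcal S$ and a random smooth function $\phi$ with $|\phi|+|\phi'|\le C$ so that, with probability at least $1-\epsilon$,
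\[
\mathcal P\cap[a\nu,b\nu]=\{y+\phi(y/\nu):y\in\mathcal S\}\cap[a\nu,b\nu].
\]
\end{theorem}

In part (b), each of about $(b-a)\nu$ particles moves by a bounded amount, and each spacing changes by a factor $1+\Boh(1/\nu)$. Part (a) shows that the displacement cannot be omitted.

We next describe the extremes of $N-\mu$. Fix a smooth, compactly supported probability density $\vartheta$, and put $\vartheta_\epsilon=\epsilon^{-1}\vartheta(\cdot/\epsilon)$. For a Gaussian field $Y$ whose covariance is $-2\ln|x-y|$ plus a smooth function, the critical multiplicative chaos is the limit in probability
\begin{equation}\label{eq:M}
M_Y(\mathrm dx)=\lim_{\epsilon\to0}\epsilon\sqrt{\ln(1/\epsilon)}\,e^{(Y*\vartheta_\epsilon)(x)}\ud x .
\end{equation}
It has full support and no atoms \cite{DRSV,La}. The limit still exists after an absolutely continuous change of law, and $M_{Y+f}=e^fM_Y$ for continuous $f$. Set
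\[
m(\nu)=2\ln\nu-\tfrac32\ln\ln\nu .
\]
Throughout, $G_+$ and $G_-$ are independent of each other and of the fields, with $\Prob(G_\pm\le y)=\exp(-e^{-y})$.

\begin{theorem}\label{thm:max}
Let $Y$ be the centered Gaussian field on $(0,\infty)$ with covariance
\begin{equation}\label{eq:cov}
\mathcal C(x,y)=\ln\frac{x+\sqrt{xy}+y}{(\sqrt x-\sqrt y)^2}.
\end{equation}
The masses $M_\pm=M_{\pm Y}((0,1])$ are almost surely finite and positive. There is a constant $c_*>0$, independent of $\alpha$ and $\rho$, such that as $s\to+\infty$,
\[
2\pi\sup_{0\le t\le s}\pm\big(N(t)-\mu(t)\big)-m(\mu(s))\longrightarrow G_\pm+\ln(c_*M_\pm)
\]
in law, jointly for the two signs.
\end{theorem}

The constant $c_*$ is inherited from the CUE and is not explicit. The theorem shows that the bound of \cite{DXZ} is sharp and supplies the next two terms.

\begin{corollary}
The variable $\sup_{t\le s}|N(t)-\mu(t)|-\frac{2}{3\pi}\ln s+\frac{3}{4\pi}\ln\ln s$ converges in law. More precisely,
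\[
\Prob\Big(2\pi\sup_{t\le s}|N(t)-\mu(t)|\le m(\mu(s))+y\Big)\to\E\exp\big(-c_*e^{-y}(M_++M_-)\big).
\]
Moreover, $\limsup_{s\to\infty}\pm(N(s)-\mu(s))/\ln s=\frac2{3\pi}$ almost surely.
\end{corollary}
\begin{proof}
The first two claims follow from Theorem \ref{thm:max} and \eqref{eq:mu}. Along a subsequence, $\sup_{t\le s}\pm(N-\mu)/\ln s$ tends almost surely to $\frac{2}{3\pi}$, which bounds the upper limit from below. The bound from above is in \cite{DXZ}. It also follows from \eqref{eq:shell} below and the Borel--Cantelli lemma.
\end{proof}

For the Pearcey process with parameter $\rho$, normalized as in \cite{Ch,DXZ21}, let $N^{\rm Pe}(s)$ count the particles in $[-s,s]$. Let $\mu^{\rm Pe}$ be the odd function equal to $\frac{3\sqrt3}{8\pi}s^{4/3}-\frac{\sqrt3\rho}{4\pi}s^{2/3}$ for $s>0$. The lower bound in the next theorem is the conjecture of \cite{Ch}.

\begin{theorem}\label{thm:pearcey}
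Almost surely, for both signs,
\[
\limsup_{s\to\infty}\frac{\pm\big(N^{\rm Pe}(s)-2\mu^{\rm Pe}(s)\big)}{\ln s}=\frac{4\sqrt2}{3\pi}.
\]
\end{theorem}

Here two endpoints contribute, and we obtain only the leading order. The three theorems rest on two general results about the following class.

\begin{definition}\label{def:sine}
Let $E\subset\R$ be a finite union of compact intervals. A family $(\cX_\nu)$ of determinantal processes, with $\nu\to\infty$, is \emph{of sine type on $E$} if there is a complex neighbourhood $\Omega$ of $E$ such that, on $\Omega\cap\R$, the process $\cX_\nu$ has a correlation kernel
\begin{equation}\label{eq:type}
S_\nu(x,y)+\sum_{a,b=\pm1}e^{\pi i\nu(ax-by)}A_{ab}(x,y;\nu),
\end{equation}
where the $A_{ab}$ are holomorphic on $\Omega^2$ and bounded uniformly in $\nu$.
\end{definition}

The $A_{ab}$ need not be small, and no symmetry is assumed. Lemma \ref{lem:criterion} shows how to read off \eqref{eq:type} from a Riemann--Hilbert (RH) problem of any size.

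\begin{theorem}\label{thm:gen1}
Let $(\cX_\nu)$ and $(\cX'_\nu)$ be of sine type on $E$.

{\rm(a)} For large $\nu$ and every interval $J\subset E$, the restrictions of $\cX_\nu$ and $\cX_\nu'$ to $J$ are within $C|J|$ in total variation.

{\rm(b)} For every $\epsilon>0$ there is $C$ such that, for large $\nu$, the two processes can be coupled so that $\cX_\nu\cap E=\tau(\cX'_\nu)\cap E$ with probability at least $1-\epsilon$. Here $\tau(x)=x+\phi(x)/\nu$, and $\phi$ is a random smooth function with $|\phi|+|\phi'|\le C$.
\end{theorem}

\begin{theorem}\label{thm:gen2}
Let $(\cX_\nu)$ be of sine type on an interval $I=[x_0,x_1]$. Let $\bar h_\nu$ be the function $2\pi(\#(\cX_\nu\cap[x_0,x])-\nu x)$ minus its average over $I$. Then $(\bar h_\nu)$ is tight in the Sobolev space $H^{-1/4}(I)$. If $\bar h_\nu\to Y$ in law along a sequence, then $M_{\pm Y}$ exist and, for every subinterval $J$,
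\[
\Big(\bar h_\nu,\ \sup_J(\pm\bar h_\nu)-m(\nu)\Big)\longrightarrow\Big(Y,\ G_\pm+\ln\big(c_*M_{\pm Y}(J)\big)\Big)
\]
in law along that sequence, jointly for the two signs. The field $Y$ is not assumed to be Gaussian.
\end{theorem}

The proofs are organized as follows. In Section \ref{sec:comp} we show that a process of sine type is close, in total variation, to the CUE weighted by a polynomial in the determinant and finitely many traces. In Section \ref{sec:ext} we use this to find the law of the CUE extremes given the limiting Gaussian field. The two Pearcey kernels are analyzed in Section \ref{sec:kernel}, and the theorems are proved in Section \ref{sec:proofs}. Two estimates for the CUE are left to the appendices.

\section{Comparison with the CUE}\label{sec:comp}

Let $\T=\R/\mathbb Z$ and $e_k(x)=e^{2\pi ikx}$. For a Haar distributed $U\in U(n)$, let $\cU_n$ be the set of $x\in\T$ such that $e_1(x)$ is an eigenvalue. This process is determinantal. Its kernel
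\[
\Pi_n(x,y)=\frac{e_n(x-y)-1}{e_1(x-y)-1}
\]
is the orthogonal projection onto the span of $e_0,\dots,e_{n-1}$. Put $d_n=\det(-U)$, and let $Z_n(x)$ be $2\pi(\#(\cU_n\cap(0,x])-nx)$ minus its average over $\T$. Then $\hat Z_n(j)=\tr U^{-j}/(ij)$ and $\E|\hat Z_n(j)|^2\le1/|j|$ for $j\ne0$.

Let $Z$ be the real stationary Gaussian field with $\hat Z(0)=0$ and $\E|\hat Z(j)|^2=1/|j|$. Its covariance is $-2\ln|2\sin\pi(x-y)|$. By \cite{DE}, the moments $\E\prod_i\hat Z_n(j_i)$ equal those of $Z$ when $\sum|j_i|\le n$. Hence $Z_n\to Z$ in law in $H^{-1/4}(\T)$.

The function $1/(e_1(u)-1)-1/(2\pi iu)$ is holomorphic for $|\operatorname{Re} u|<1$. Therefore $(\cU_n)$ is of sine type on any $E\subset(0,1)$. A union of independent families of sine type on disjoint sets is again of sine type, because the off-diagonal blocks of $S_\nu$ can be absorbed in the $A_{ab}$. The definition is also invariant under affine maps, with $\nu$ rescaled. After an affine map that converges as $\nu\to\infty$, and a slight enlargement of $E$, we may thus assume that
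\begin{equation}\label{eq:normal}
E\subset(0,1)\quad\text{and}\quad \nu=n\ \text{is an integer}.
\end{equation}

\subsection{Stability in trace norm}

Let $K$ be a trace class operator on $L^2(\T)$ with singular values $s_j$. The singular value decomposition, the Cauchy--Binet formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CB}
\frac1{k!}\int_{\T^k}\big|\det[K(x_i,x_j)]\big|\ud x\le\sum_{j_1<\dots<j_k}s_{j_1}\cdots s_{j_k}\le\frac{\|K\|_1^k}{k!}.
\end{equation}
The inclusion--exclusion series for the Janossy densities therefore defines a complex measure $P_K$ on finite configurations, with $\int\prod_i(1+g(x_i))\ud P_K=\det(1+gK)$ for bounded $g$. The map $K\mapsto P_K$ is entire from the trace class to the space of measures with the total variation norm $\|\cdot\|$. The marginal $P_K|_E$ depends only on $1_EK1_E$.

\begin{lemma}\label{lem:stab}
If $\Pi$ is an orthogonal projection of finite rank, then $\|P_K\|\le e^{3\|K-\Pi\|_1}$. Consequently, if $\|K-\Pi\|_1$ and $\|K'-\Pi\|_1$ are at most $R$, then
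\[
\|P_K-P_{K'}\|\le C_R\|K-K'\|_1,
\]
where $C_R$ depends only on $R$.
\end{lemma}
\begin{proof}
By continuity, we may assume that $K$ and $\Pi$ act on one finite-dimensional subspace and that $1-K$ is invertible. The Janossy densities are then $\det(1-K)\det[L(x_i,x_j)]$ with $L=K(1-K)^{-1}$. Choose a unitary $W$ with $WL=|L|$. By \eqref{eq:CB},
\[
\|P_K\|\le|\det(1-K)|\det(1+|L|)=|\det(1-K+WK)|=|\det(B+Q)|,
\]
where $B=1-\Pi+W\Pi$ and $Q=(W-1)(K-\Pi)$.

The matrix $B^*B-1$ is off-diagonal with respect to $\Pi$. So the spectrum of $B^*B$ is symmetric about $1$ and lies in $[0,2]$. Each symmetric pair has product at most $1$. Hence the product of all but $k$ singular values of $B$ is at most $2^{k/2}$, and the same bound holds for its minors of codimension $k$ in any orthonormal bases. Expanding in bases that make $Q$ diagonal, we get
\[
|\det(B+Q)|\le\prod_j\big(1+\sqrt2s_j(Q)\big)\le e^{2\sqrt2\|K-\Pi\|_1}.
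\]
The second claim follows from Cauchy's estimate.
\end{proof}

\subsection{A polynomial density}

The next proposition is the central step. It can be viewed as a total variation form of the boson--fermion correspondence.

\begin{proposition}\label{prop:poly}
Let $(\cX_n)$ be of sine type on $E$, with \eqref{eq:normal}. There are $c,C>0$ such that, for $q\ge1$ and $n>2q$, some function $F=F_{n,q}$ of $\cU_n$ satisfies $\E F=1$, $\E|F|^2\le e^{Cq^2}$ and
\begin{equation}\label{eq:poly}
\sup_{|G|\le1}\big|\E G(\cX_n\cap E)-\E[F\,G(\cU_n\cap E)]\big|\le Ce^{-cq}.
\end{equation}
It is a polynomial in $d_n^{\pm1}$ and $\hat Z_n(j)$, $|j|\le2q$, whose degree and coefficients are bounded uniformly in $n$. In particular, for every set $B$ of configurations,
\begin{equation}\label{eq:contig}
\Prob(\cX_n\cap E\in B)\le Ce^{-cq}+e^{Cq^2}\Prob(\cU_n\cap E\in B)^{1/2}.
\end{equation}
\end{proposition}
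\begin{proof}
Multiply \eqref{eq:type} by $e^{\pi in(x-y)}$, which does not change the process. The kernel on $E$ becomes $\Pi_n+T$, where
\begin{equation}\label{eq:T}
T(x,y)=\sum_{a,b\in\{0,1\}}\oint\!\!\oint\frac{e_{an}(x)}{\zeta-x}\,\frac{e_{-bn}(y)}{\zeta'-y}\,\tilde A_{ab}(\zeta,\zeta')\ud\zeta\ud\zeta' .
\end{equation}
We have used Cauchy's formula on a fixed contour around $E$, and the $\tilde A_{ab}$ are uniformly bounded. Extend $T$ by zero outside $E^2$. As an integral of rank one operators, it satisfies $\|T\|_1\le C$.

The set $e_1(E)$ has connected complement in $\C$. By the Bernstein--Walsh theorem \cite[Section 6.3]{Ra}, the function $1/(\zeta-x)$ can be approximated on $E$ within $Ce^{-cq}$ by a linear combination of $e_1,\dots,e_q$, uniformly in $\zeta$. By Bernstein's lemma, the approximant is at most $e^{Cq}$ on $\T$. The same holds with $e_{-1},\dots,e_{-q}$.

In \eqref{eq:T}, use positive frequencies in $x$ when $a=1$ and negative ones when $a=0$. Use positive frequencies in $y$ when $b=1$ and negative ones when $b=0$. We obtain an operator on $L^2(\T)$,
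\[
T'(x,y)=\sum_{k,l}t_{kl}\,e_k(x)\overline{e_l(y)},\qquad k\in[-q,-1]\cup[n+1,n+q],\quad l\in[1,q]\cup[n-q,n-1],
\]
with $\|T-1_ET'1_E\|_1\le Ce^{-cq}$ and $|t_{kl}|\le e^{Cq}$. By Lemma \ref{lem:stab}, the law of $\cX_n\cap E$ is within $Ce^{-cq}$ of $P_{\Pi_n+T'}|_E$.

The frequencies were chosen so that $T'=(1-\Pi_n)T'\Pi_n$. Thus the functions $e_l+T'e_l$ and $e_l$, $0\le l<n$, are biorthogonal. By Andr\'eief's identity, $P_{\Pi_n+T'}$ is carried by $n$-point configurations, and its density with respect to the CUE is
\[
F=\frac{\det[(e_l+T'e_l)(x_j)]}{\det[e_l(x_j)]}.
\]
The same identity gives $\E F=1$ and $\E|F|^2=\det(1+T'^*T')\le e^{Cq^2}$.

Let $\chi(z)=\sum_ja_jz^{n-j}$ be the characteristic polynomial of $U$, and write $z^k\equiv\sum_{0\le l<n}c_{lk}z^l$ modulo $\chi$. Then $F=\det[\delta_{l'l}+\sum_kc_{l'k}t_{kl}]$, where $l,l'$ run over the $2q$ indices above. For $k>n$, the remainder of $z^k$ is $z^k-p\chi$, with $p$ the polynomial part of $z^k/\chi$ at infinity. For $k<0$, the same holds with $p$ the principal part at $0$. Since $a_{n-j}=d_n\bar a_j$, the relevant $c_{lk}$ are polynomials in $d_n^{\pm1}$ and $a_j,\bar a_j$, $j\le2q$, which do not depend on $n$. Newton's identities express these $a_j$ through traces. Finally, \eqref{eq:contig} follows from the Cauchy--Schwarz inequality.
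\end{proof}

\subsection{Smooth displacements}

We need a version of Johansson's change of variables \cite{Jo}. Let $(u,v)=\sum_j|j|\hat u(j)\overline{\hat v(j)}$ be the Cameron--Martin product of $Z$.

\begin{lemma}\label{lem:shift}
Let $\phi$ be smooth and real on $\T$, with mean $\phi_0$, and put $\tau(x)=\tau_\phi(x)=x-\phi(x)/(2\pi n)$. Let $Z_n^\tau$ and $d_n^\tau$ be computed from $\tau(\cU_n)$. Then, in probability,
\[
\sup|Z_n^\tau\circ\tau-Z_n-\phi+\phi_0|\to0,\qquad d_n^\tau-e^{-i\phi_0}d_n\to0 .
\]
Uniformly over measurable $G$ with $|G|\le1$,
\begin{equation}\label{eq:shift}
\E G(\cU_n)=\E\big[G(\tau(\cU_n))\,e^{-(Z_n,\phi)-(\phi,\phi)/2}\big]+o(1).
\end{equation}
\end{lemma}
\begin{proof}
The function $Z_n^\tau\circ\tau-Z_n-\phi$ is constant, and integration against $\tau'$ shows that the constant tends to $-\phi_0$. Also, $d_n^\tau/d_n=\exp(-\frac in\sum_j\phi(x_j))$.

Changing variables in the CUE density gives $\E G(\cU_n)=\E[G(\tau(\cU_n))J_n]$, where $\ln J_n=\sum_{j,k}\ell(x_j,x_k)$ and
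\[
\ell(x,y)=\ln\frac{\sin\pi(\tau x-\tau y)}{\sin\pi(x-y)}=-\frac{\phi(x)-\phi(y)}{2n}\cot\pi(x-y)-\frac{(\phi(x)-\phi(y))^2}{8n^2\sin^2\pi(x-y)}+\Boh(n^{-3})
\]
in every $C^r$ norm. The terms $j=k$ give the Jacobian. Write the counting measure as $n\ud x+\mathrm dZ_n/(2\pi)$. The Lebesgue part of $\ln J_n$ tends to $-(\phi,\phi)/2$, since the term of order $1/n$ in $\ell$ has integral zero. The mixed part is $-(Z_n,\phi)+o(1)$ in probability, and the part quadratic in $Z_n$ tends to zero. Both $J_n$ and $e^{-(Z_n,\phi)-(\phi,\phi)/2}$ have means tending to one, the latter by the strong Szeg\H o theorem. Their common limit in law also has mean one. So both are uniformly integrable, and their difference tends to zero in $L^1$.
\end{proof}

Taking $\phi$ constant shows that $d_n$ is asymptotically uniform and independent of $Z_n$.

\section{Extremes of the CUE given the limiting field}\label{sec:ext}

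The function $Z_n$ is, up to sign, twice the imaginary part of the logarithm of the characteristic polynomial. From Paquette and Zeitouni \cite{PZ} we use only the following fact:
\begin{equation}\label{eq:PZ}
\sup_\T Z_n-m(n)\ \text{converges in law to a finite random variable.}
\end{equation}
We also need a tail bound, which is proved in Appendix \ref{app:tail}.

\begin{lemma}\label{lem:tail}
For $n\ge3$ and $y\in\R$, we have $\Prob(\sup_\T|Z_n|>m(n)+y)\le C(1+y_+)e^{-y}$.
\end{lemma}

To apply Proposition \ref{prop:poly}, we need convergence jointly with the field.

\begin{proposition}\label{prop:CUE}
There is $c_*\in(0,\infty)$ such that, if the arcs $J_n$ converge to an arc $J$ of positive length, then
\[
\Big(Z_n,\ d_n,\ \sup_{J_n}(\pm Z_n)-m(n)\Big)\longrightarrow\Big(Z,\ d,\ G_\pm+\ln\big(c_*M_{\pm Z}(J)\big)\Big)
\]
in law, jointly for the two signs. Here $d$ is uniform on the unit circle and independent of $(Z,G_+,G_-)$.
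\end{proposition}

We identify subsequential limits through their invariance properties. This is in the spirit of Biskup and Louidor \cite{BL} and of Shamov's description of subcritical chaos \cite{Sha}. We claim no priority for the law of the global CUE maximum itself, for which see \cite{PZ,LNPZ}.

\subsection{The Gaussian field}

Fix an even, smooth, nonnegative function $k$, supported in $[-\frac12,\frac12]$, with $\hat k\ge0$ and $k(0)=1$. In this section $|x-x'|$ is the distance on $\T$. Let $X_0$ be the smooth stationary Gaussian field with no constant mode and Fourier variances $\frac2{|j|}\int_{|j|}^\infty\hat k$. Let $(X_t)_{t\ge0}$ start from $X_0$ and have independent centered Gaussian increments with covariance $2k(e^t|x-x'|)\ud t$. Denote its filtration by $(\cF_t)$, and put $X=X_\infty$ and $X^t=X-X_t$.

The Fourier variances of $X^t$ are $\frac2{|j|}\int_0^{|j|e^{-t}}\hat k$ for $j\neq0$, and $2e^{-t}\hat k(0)$ for $j=0$. Hence $X$ has the law of $Z+\xi$, with $\xi$ an independent Gaussian constant. By Kakutani's theorem, the laws of $X^t$ and $X$ are equivalent.

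For $a>0$ put
\[
R_t(x)=a+2t-X_t(x),\qquad D^a_t(\mathrm dx)=R_t(x)\,1_{\{R_u(x)>0,\ u\le t\}}\,e^{X_t(x)-t}\ud x,
\]
and let $B_a$ be the event that $R_t(x)>1$ for all $t$ and $x$. We use the following facts from \cite{DRSV,La}, applied on arcs and conditionally on $X_0$:
\begin{itemize}
\item $\Prob(B_a)\to1$ as $a\to\infty$;
\item the martingale $D_t^a$ converges almost surely and in $L^1$ to a measure $D^a$;
\item on $B_a$, the measure $D^a$ is a fixed positive multiple of $M_X$.
\end{itemize}

Up to a constant, the measure $D^a(\mathrm dx)\ud\Prob$ thus equals $\mathrm dx\ud Q_x^a$. Here $Q^a_x$ is the probability whose density on $\cF_t$ is proportional to the density of $D^a_t$ at $x$. Write
\begin{equation}\label{eq:spine}
X_t(x')=X_0(x')+\int_0^tk(e^u|x'-x|)\ud X_u(x)+X_t^\perp(x').
\end{equation}
The Gaussian process $X^\perp$ has independent increments and is independent of $X_0$ and $(X_u(x))_u$. Under $Q^a_x$ it keeps its law and this independence. By Girsanov's theorem, $R_t(x)/\sqrt2$ becomes a three-dimensional Bessel process. In particular, $X_t(x)/t\to2$ for $M_X$-almost every $x$, so $M_X$ and $M_{-X}$ are mutually singular.

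\subsection{Subsequential limits}

The upper semicontinuous functions $\T\to[-\infty,\infty]$ form a compact metrizable space under convergence of hypographs. Restriction to an open set and the supremum over $\T$ are continuous for this convergence. Let $\eta_n^\pm$ be the upper semicontinuous version of $\pm(Z_n+\xi)-m(n)$, and put $\eta_n=(\eta_n^+,\eta_n^-)$.

Fix a subsequence along which $(Z_n+\xi,\eta_n,d_n)\to(X,\eta,d)$ in law. The pair $(X,\eta)$ is rotation invariant. By Lemma \ref{lem:shift} with constant $\phi$, the variable $d$ is uniform and independent of it. Let $\kappa_X$ be the conditional law of $\eta$ given $X$. By equivalence of laws, $\kappa_{X^t}$ is also defined.

\begin{lemma}\label{lem:prop}
The following statements hold.
\begin{enumerate}
\item[\rm(1)] For smooth $\phi$, almost surely $\kappa_{X+\phi}$ is the image of $\kappa_X$ under $\eta^\pm\mapsto\eta^\pm\pm\phi$.
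\item[\rm(2)] Under $\kappa_X$, the restrictions of $\eta$ to open arcs with disjoint closures are independent.
\item[\rm(3)] If $\tilde\eta$ is drawn from $\kappa_{X^t}$ and $J$ is an arc of length $e^{-t}/8$, then
\[
\Prob\big(\sup_J\tilde\eta^+>y-2t\big)\le C(1+y_+)e^{-y},
\]
with $C$ independent of $t$ and $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\phi$ of mean zero, item (1) follows by passing to the limit in \eqref{eq:shift} and comparing with the Cameron--Martin formula. For constant $\phi$, it follows from the independence of $\xi$.

Before proving the other items, we establish a transfer principle. Let $E\ne\T$ be a finite union of disjoint closed arcs. On the interior of each arc, subtract the average of $X$ over that arc from $X$ and $\eta^+$, and add it to $\eta^-$. Call the result the \emph{local pair} $(\bar X,\bar\eta)$. Its analogue at finite $n$ is a function of the configuration in $E$.

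By (1), the conditional law of $\bar\eta$ given $X$ is invariant under smooth shifts of $X$ that are locally constant near $E$. By Kolmogorov's zero--one law, it is therefore a function of the variables $\int X\psi$, where $\psi\in H^{-1/2}$ annihilates all these shifts. Such a $\psi$ is supported in $E$ and has zero mass on each arc. By contracting and mollifying, it is a limit in $H^{-1/2}$ of smooth functions with these properties and with support in the interior of $E$. So the conditional law of $\bar\eta$ given $X$ depends only on $\bar X$.

Now let $(\cX_n)$ be of sine type on $E$, and suppose that its local pair converges in law along our subsequence. By Proposition \ref{prop:poly}, the limit is within $Ce^{-cq}$ of the law of $(\bar X,\bar\eta)$ weighted by some function $F(X,d)$. By the previous paragraph, $\E[F(X,d)\mid\bar X,\bar\eta]$ depends only on $\bar X$. Letting $q\to\infty$, we obtain:
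\begin{quote}
$(*)$ The limit has a density with respect to the law of $(\bar X,\bar\eta)$, and this density depends only on the first component.
\end{quote}

For (2), apply $(*)$ to the union of independent copies of $\cU_n$, one on each arc. The limit is the product of the laws of the individual local pairs. Its first marginal and the law of $\bar X$ are Gaussian and not singular, so they are equivalent by the Feldman--H\'ajek theorem. Hence the conditional law of $\bar\eta$ given $\bar X$ is a product.

For (3), let $I=[0,\frac14]$ and $n'=\lfloor e^{-t}n\rfloor$. Pass to a further subsequence along which $\cU_{n'}$ gives a limit $(X',\eta')$ with conditional law $\kappa'$. The dilation of $\cU_n$ by $n/n'$ is of sine type on $I$, with density $n'$. Also, $m(n)-m(n')\to2t$. By $(*)$ for the sequence $n'$, the conditional law of $\bar\eta(e^{-t}\cdot)+2t$ given the dilated field is almost everywhere the one prescribed by $\kappa'$ on $I$.

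By equivalence of laws, we may evaluate this identity at the field $X^t(e^{-t}\cdot)$, which on $I$ has the law of $X'^{\,0}$. So, inside $I$, the function $\tilde\eta^+(e^{-t}\cdot)+2t$ has the law of $\tilde\eta'^+$, where $\tilde\eta'$ is drawn from $\kappa'_{X'^{\,0}}$. By (1), adding an independent $X_0'$ to $\tilde\eta'^+$ gives the law of $\eta'^+$. Hence
\[
\Prob(\sup\tilde\eta'^+>y)\,\Prob(\min X_0'>-1)\le\Prob(\sup\eta'^+>y-1).
\]
Lemma \ref{lem:tail}, averaged over $\xi$, bounds the right side. Rotation invariance finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:CUE}}

Draw $\eta$ from $\kappa_X$, given the whole process $(X_t)$. Define the random measure
\[
\Lambda^y_X(A)=\E\big[\#\{x\in A:\eta^+(x)>y\}\mid X\big].
\]

\emph{Step 1: $\Lambda_X^y\le C_yM_X$.} Let $A$ be a dyadic arc and let $t$ be a large multiple of $\ln2$. Cut $A$ into arcs $J$ of length $e^{-t}/8$, and let $\mathcal N_t$ count those that meet $\{\eta^+>y\}$. By items (1) and (3) of Lemma \ref{lem:prop},
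\[
\Prob\big(\sup_J\eta^+>y\mid\cF_t\big)\le C(1+z_+)e^{-z},\qquad z=y+2t-\sup_JX_t .
\]
Put $o_t(x)=\sup_{|x'-x|\le e^{-t}}|X_t(x')-X_t(x)|$. If $R_u>1$ everywhere for $u\le t$, the last bound is at most $C_yR_t(x)e^{X_t(x)-2t+o_t(x)}$ for every $x\in J$. Averaging over $x$ and summing over $J$ gives, for $r<t$,
\begin{equation}\label{eq:first}
\E[\mathcal N_t1_{B_a}\mid\cF_r]\le C_y\int_AQ^a_x\big[e^{o_t(x)}\mid\cF_r\big]\,D_r^a(\mathrm dx).
\end{equation}
By \eqref{eq:spine} and integration by parts, $o_t(x)$ is at most
\begin{multline*}
e^{-t}\|\partial X_r\|_\infty+Ce^{r-t}|X_t(x)-X_r(x)|+C\int_r^te^{u-t}|X_t(x)-X_u(x)|\ud u\\
+\int_{|x'-x|\le e^{-t}}|\partial(X_t^\perp-X_r^\perp)(x')|\ud x',
\end{multline*}
where $\partial$ is the spatial derivative. The first term is $\cF_r$-measurable and tends to zero. Under $Q_x^a$, we have $|X_t(x)-X_u(x)|\le2(t-u)+\sqrt2|\beta_t-\beta_u|$ for a three-dimensional Brownian motion $\beta$. The derivative in the last term is Gaussian with variance $\Boh(e^{2t})$. By Jensen's inequality, the last three terms have conditional exponential moments bounded by absolute constants.

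As $t\to\infty$, the count $\mathcal N_t$ increases to $\#\{x\in A:\eta^+(x)>y\}$. So \eqref{eq:first} gives $\E[\Lambda^y_X(A)1_{B_a}\mid\cF_r]\le C_yD_r^a(A)$. Let $r\to\infty$ and then $a\to\infty$.

\emph{Step 2: $\Lambda_X^y=ce^{-y}M_X$ for a deterministic $c\ge0$.} Let $A_j$ be the arc of length $2^{-j}$ centered at $x$. By Step 1 and the differentiation theorem for measures,
\[
p_y(x,X)=\sup_{\epsilon>0}\limsup_{j\to\infty}\frac{\Lambda_X^{y+\epsilon}(A_j)}{M_X(A_j)}
\]
is a density of $\Lambda_X^y$ with respect to $M_X$. We have $M_X=e^{X_t}M_{X^t}$, and $X_t$ is continuous. So item (1) of Lemma \ref{lem:prop} gives, almost surely for all $x$,
\[
p_y(x,X)=e^{-X_t(x)}\,p_{y-X_t(x)}(x,X^t).
\]
The right side is a function of $(R_u(x))_{u\ge t}$ and of the increments of $X^\perp$ after time $t$. Under $Q^a_x$ these two processes are independent, and each has a trivial tail $\sigma$-field. Hence $p_y(x,X)$ is $Q^a_x$-almost surely constant, for almost every $x$.

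The constant does not depend on $a$, because $D^a$ increases with $a$. It does not depend on $x$, by rotation invariance. Thus $\Lambda_X^y=c(y)M_X$. Item (1) with $\phi\equiv u$ gives $c(y)e^u=c(y-u)$, as required.

\emph{Step 3: conclusion.} The same argument applies to $\eta^-$ and $M_{-X}$. Given $X$, the points where $\max(\eta^+,\eta^-)>y$, marked by the values of $\eta$, form a finite marked point process. It has no fixed atoms by Step 1, and independent increments by item (2) of Lemma \ref{lem:prop}. It is therefore a Poisson process \cite{Kal}. Since $M_X$ and $M_{-X}$ are singular, the points of $\eta^+$ and those of $\eta^-$ are conditionally independent.

In particular, $\Prob(\sup\eta^+\le y)=\E\exp(-ce^{-y}M_X(\T))$. The right side is strictly decreasing in $c$. By \eqref{eq:PZ}, the constant $c$ is positive and does not depend on the subsequence; call it $c_*$. Reflection of the circle shows that $\eta^-$ has the same constant. Almost surely $\eta^\pm=-\infty$ at the endpoints of $J$, so the suprema over $J_n$ converge to those over $J$. Removing $\xi$ gives the proposition. \qed

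\section{Asymptotic analysis of the kernels}\label{sec:kernel}

\subsection{RH characterizations and sine type}

\begin{lemma}\label{lem:criterion}
Suppose that, near $E$, the process $\cX_\nu$ has kernel
\begin{equation}\label{eq:criterion}
\frac{T'(y)}{2\pi i(T(x)-T(y))}\sum_{a,b=\pm1}b\,e^{\pi i\nu(ax-by)}\big(B(y)^{-1}B(x)\big)_{ba}.
\end{equation}
Here $B=B_\nu$ is a square matrix with two columns labelled $\pm1$. Suppose that, on a complex neighbourhood of $E$, the matrices $B^{\pm1}$ are holomorphic and uniformly bounded, and the holomorphic functions $T=T_\nu$ converge uniformly to an injective function. Then $(\cX_\nu)$ is of sine type on $E$.
\end{lemma}
\begin{proof}
We have \eqref{eq:type} with
\begin{equation}\label{eq:A}
A_{ab}(x,y)=\frac{b}{2\pi i}\left[\frac{T'(y)(B(y)^{-1}B(x))_{ba}}{T(x)-T(y)}-\frac{\delta_{ab}}{x-y}\right].
\end{equation}
The singularity at $x=y$ is removable. The maximum principle gives a uniform bound on a smaller neighbourhood.
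\end{proof}

We recall the RH description of $K_\alpha$ from \cite{KMW} and \cite[Section 3.1]{DXZ}. Let $E_{ij}$ be the matrix units and $\omega=e^{2\pi i/3}$. There is a $3\times3$ function $\Psi$, with $\det\Psi=z^{-\alpha}$, which is analytic off the rays $\arg z=0,\pm\frac\pi4,\pm\frac{3\pi}4,\pi$. Its jump is $E_{12}-E_{21}+E_{33}$ on the positive axis and $I+E_{21}$ on the rays $\arg z=\pm\frac\pi4$, all oriented outwards. The other three jumps commute with $E_{11}$. As $z\to\infty$ in the upper half-plane,
\begin{equation}\label{eq:Psi}
\Psi(z)=z^{-(\alpha+1)/3}C_0\big(I+\Boh(z^{-1})\big)V(z)D_0\,e^{\diag(\theta_1,\theta_2,\theta_3)},\qquad\theta_k=\tfrac32z_k^2+\rho z_k .
\end{equation}
Here $z_k=\omega^kz^{1/3}$, and the $k$-th column of $V(z)$ is $(z_k^2,z_k,1)^t$. The matrices $C_0$ and $D_0$ are constant and invertible, and $D_0$ is diagonal. In the lower half-plane the expansion is the same, multiplied on the right by the inverse of the jump on the positive axis. So the continuation $\Psi_+$ of $\Psi$ across that axis from above satisfies \eqref{eq:Psi} for $|\arg z|<\frac\pi4$.

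With $\widetilde\Psi=\Psi_+(I+E_{21})$, one has
\begin{equation}\label{eq:K}
K_\alpha(t,u)=\frac{\big(\widetilde\Psi(u)^{-1}\widetilde\Psi(t)\big)_{21}}{2\pi i(t-u)}=\frac{(-1,1,0)\,\Psi_+(u)^{-1}\Psi_+(t)\,(1,1,0)^t}{2\pi i(t-u)}.
\end{equation}
Near $0$, the matrix $\widetilde\Psi$ is an analytic invertible matrix times a matrix that differs from $I$ only in its second column, which is $(\Boh(\ln z),z^{-\alpha},\Boh(\ln z))^t$.

For the Pearcey kernel \cite{BK}, \cite[Section 2]{DXZ21}, the last expression in \eqref{eq:K} holds with a different $\Psi_+$. For a negative argument, the corresponding vector is replaced by $(-1,0,1)$ or $(1,0,1)^t$. In sectors around both half-lines, this $\Psi_+$ has the form
\[
C_0\big(I+\Boh(z^{-1})\big)\diag(z^{-1/3},1,z^{1/3})\,L_0\,e^{\diag(\theta_1,\theta_2,\theta_3)},\qquad\theta_k=\tfrac34\omega^{2k}z^{4/3}+\tfrac\rho2\omega^kz^{2/3},
\]
with constant invertible $C_0$ and $L_0$.

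\begin{proposition}\label{prop:type}
The family $\mathcal P/\nu$ is of sine type on every compact interval in $(0,\infty)$. The image of the Pearcey process under $\mu^{\rm Pe}/\nu$ is of sine type on every finite union of compact intervals in $\R\setminus\{0\}$.
\end{proposition}
\begin{proof}
Define $s$ and $T$ by $\mu(s)=\nu$ and $\mu(sT(x))=\nu x$. Then $T(x)\to x^{3/2}$ uniformly near the interval. We have $\theta_2-\theta_1=2\pi i(\mu+\alpha/3)$ and $V(sT)=\diag(s^{2/3},s^{1/3},1)V(T)$. Insert \eqref{eq:Psi} in \eqref{eq:K}. Left factors that do not depend on $x$ cancel. The scalar factors $z^{-(\alpha+1)/3}$ and $e^{(\theta_1+\theta_2)/2}$ only conjugate the kernel. We obtain \eqref{eq:criterion} with
\begin{equation}\label{eq:B}
B(x)=\big(I+\Boh(s^{-1/3})\big)V(T(x))D_1,
\end{equation}
where $D_1$ is constant and diagonal. Columns $2$ and $1$ are labelled $+1$ and $-1$.

For the Pearcey kernel, $\theta_2-\theta_1=2\pi i\mu^{\rm Pe}$ on the positive axis, and $\theta_3-\theta_1=2\pi i\mu^{\rm Pe}$ on the negative axis. The left factor $C_0\diag(s^{-1/3},1,s^{1/3})$ is the same on both half-lines and cancels. So the same argument applies, with $T(x)\to\operatorname{sgn}(x)|x|^{3/4}$ and with columns $2$ and $3$ exchanged near the negative axis.
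\end{proof}

\subsection{The limiting field}

For $x$ in a compact subset of $(0,\infty)$ and large $\nu$, put
\[
h_\nu(x)=2\pi\big(N(\mu^{-1}(\nu x))-\nu x\big).
\]
We first determine the limit of $h_\nu$ modulo constants.

\begin{proposition}\label{prop:CLT}
For real $f\in C_c^\infty(0,\infty)$, the variable $\int h_\nu f'$ converges in law to $\int Yf'$, where $Y$ has covariance \eqref{eq:cov}.
\end{proposition}
\begin{proof}
All operators are restricted to a compact interval $I\subset(0,\infty)$ whose interior contains the support of $f$. Lagrange interpolation gives
\[
\big(V(w)^{-1}V(z)\big)_{lk}=\frac{z-w}{3w_l^2(z_k-w_l)}.
\]
Put $z_+(x)=\omega^2\sqrt x$ and $z_-(x)=\omega\sqrt x$. By \eqref{eq:A} and \eqref{eq:B}, the operator $(A_{ab})$ on $L^2(I)^2$ converges in trace norm. Up to conjugation by a constant diagonal matrix, its limit is $\mathcal K-\mathcal K^0$, where
\[
\mathcal K_{ab}=\frac{\delta_{ab}}2+\mathrm{p.v.}\frac{b\,z_b'(y)}{2\pi i(z_a(x)-z_b(y))},\qquad\mathcal K^0_{ab}=\delta_{ab}\Big(\frac12+\mathrm{p.v.}\frac{a}{2\pi i(x-y)}\Big).
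\]
Thus $\mathcal K$ is the boundary value $\mathsf C_+$ of the Cauchy transform $\mathsf C$ on the contour $\Sigma$ made of $z_-(I)$ and the reversed segment $z_+(I)$.

Let $g=e^{\lambda f}-1$ with $\lambda$ real and small. The expectation of $\exp(\lambda\sum f(x))$, where $x$ runs over $\mathcal P/\nu$, equals
\[
\det(1+gS_\nu)\det(1+AW),\qquad W_{ba}=e^{-\pi i\nu bx}(1+gS_\nu)^{-1}g\,e^{\pi i\nu ax}.
\]
The operator $e^{-\pi i\nu ax}S_\nu e^{\pi i\nu ax}$ converges strongly to $\mathcal K^0_{aa}$. With the Riemann--Lebesgue lemma, this shows that $W\to(1+g\mathcal K^0)^{-1}g$ weakly, with bounded norms. The second determinant therefore tends to
\[
\Delta(\lambda)=\det\big((1+g\mathcal K^0)^{-1}(1+g\mathcal K)\big).
\]

The equation $u+g\mathsf C_+u=v$ is a scalar RH problem, with solution $\mathsf Cu=e^{-\lambda\mathsf Cf}\,\mathsf C(e^{\lambda p}v)$, where $p=\mathsf C_-f$. Hence $(\partial_\lambda g)\mathcal K(1+g\mathcal K)^{-1}=fe^{-\lambda p}\mathcal Ke^{\lambda p}$. This operator differs from $f\mathcal K$ by one with a smooth kernel, whose trace is
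\[
\frac{\lambda}{2\pi i}\int_\Sigma f\ud p=\frac{\lambda}{2\pi^2}\iint\ln\left|\frac{z_+(x)-z_-(y)}{z_+(x)-z_+(y)}\right|f'(x)f'(y)\ud x\ud y=:\lambda\sigma^2 .
\]
The equality follows by two integrations by parts, and $4\pi^2\sigma^2=\iint\mathcal Cf'f'$. The same computation for $\mathcal K^0$ gives $\lambda\sigma_0^2$, with $-2\ln|x-y|$ in place of $\mathcal C$. The two diagonal blocks of $\mathcal K-\mathcal K^0$ are opposite, so $\tr f(\mathcal K-\mathcal K^0)=0$. Therefore
\[
\partial_\lambda\ln\Delta=\tr\Big[(\partial_\lambda g)\big(\mathcal K(1+g\mathcal K)^{-1}-\mathcal K^0(1+g\mathcal K^0)^{-1}\big)\Big]=\lambda(\sigma^2-\sigma_0^2).
\]
By the Kac--Akhiezer formula \cite{BS}, $e^{-\lambda\nu\int f}\det(1+gS_\nu)\to e^{\lambda^2\sigma_0^2/2}$. So $\sum f(x)-\nu\int f=-\frac1{2\pi}\int h_\nu f'$ is asymptotically centered normal with variance $\sigma^2$.
\end{proof}

The next estimate controls the additive constant.

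\begin{proposition}\label{prop:var}
There is $C$ such that, for every bounded $\psi$ with compact support in $(0,\infty)$,
\[
\limsup_{\nu\to\infty}\E\Big(\int h_\nu\psi\Big)^2\le C\int x\psi(x)^2\ud x .
\]
\end{proposition}
\begin{proof}
The mean tends to zero by \eqref{eq:mu}, so we bound the variance. Put $\mathsf M=\widetilde\Psi E_{12}\widetilde\Psi^{-1}$. By \eqref{eq:K},
\[
\mathsf k(t,u):=K_\alpha(t,u)K_\alpha(u,t)=\frac{\tr\mathsf M(t)\mathsf M(u)}{4\pi^2(t-u)^2}.
\]
We have $\mathsf M(t)=\Boh(t^\alpha)$ at $0$ and $\mathsf M(t)=\Boh(t^{2/3})$ at infinity. On bounded sets, $K_\alpha(t,u)=\Boh(u^\alpha)$. By \eqref{eq:Psi} and \eqref{eq:K},
\begin{equation}\label{eq:kbound}
|\mathsf k(t,u)|\le\frac{C(u/t)^{2/3}}{(u-t)^2}\quad(1\le t<u),\qquad|\mathsf k(t,u)|\le Ct^\alpha u^{-4/3}\quad(t\le1,\ u\ge2).
\end{equation}

We claim that $\int_0^\infty\mathsf k(t,u)\ud u=K_\alpha(t,t)$. The function $\Psi E_{11}\Psi^{-1}$ has no jumps in $|\arg z|>\frac\pi4$. Let $\mathsf R$ be its continuation from there to $\C\setminus[0,\infty)$. The product of the three remaining jumps is $I+E_{12}$, so $\mathsf R_+-\mathsf R_-=-\mathsf M$. At $0$, we have $\mathsf R=\Boh(1+|z^\alpha\ln z|)$. At infinity, $\mathsf R=\Boh(z^{2/3})$, because $\pm\operatorname{Re}(\theta_2-\theta_1)\le0$ for large $z$ with $0\le\pm\arg z\le\frac\pi4$. For $r(z)=\tr\mathsf M(t)\mathsf R(z)$, Cauchy's formula gives
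\[
r'(z)=-\frac1{2\pi i}\int_0^\infty\frac{\tr\mathsf M(t)\mathsf M(u)}{(u-z)^2}\ud u .
\]
As $z\to t$ vertically from above, $r'(z)\to2\pi iK_\alpha(t,t)$ by \eqref{eq:K}. The claim follows.

For a Lipschitz function $f$ of bounded support, we deduce that
\[
\Var\sum_kf(t_k)=\frac12\iint(f(t)-f(u))^2\,\mathsf k(t,u)\ud t\ud u .
\]
Suppose that $f$ is constant on $[0,2]$, and put $w(v)=e^{2|v|/3}/\sinh^2(v/2)$. By \eqref{eq:kbound}, after integrating its second bound over $t\le 1$, the variance is at most
\[
C\iint_{\R^2}\big(f(e^v)-f(e^{v'})\big)^2w(v-v')\ud v\ud v'\le C\int v^2w(v)\ud v\int tf'(t)^2\ud t .
\]
Apply this to $f(t)=2\pi\int_{\mu(t)/\nu}^\infty\psi$, and use $t\mu'(t)\le C\mu(t)$ for large $t$.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:gen1}}

Assume \eqref{eq:normal}. By \eqref{eq:T}, we have $\|1_JT1_J\|_1\le C|J|$. By Lemma \ref{lem:stab}, both processes are within $C|J|$ of the CUE on $J$. This proves (a).

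For (b), it suffices to show that every sequence of values of $n$ has a subsequence along which some fixed $C$ works. Choose enlargements $E\subset E_1\subset E_2$, each inside the interior of the next, such that both families are of sine type on $E_2$. Apply Proposition \ref{prop:poly} on $E_2$ with $Ce^{-cq}\le\epsilon$. This gives polynomials $F_n$ and $F_n'$, and we may assume that their coefficients converge.

Let $\mathbb G=\C^{2q}\times\{|d|=1\}$, written as an additive group, and put $v_n=(\hat Z_n(1),\dots,\hat Z_n(2q),d_n)$. Then $v_n$ converges in law to a positive continuous density $\gamma$ with respect to Haar measure. The difference $F_n-F_n'$ has mean zero and is bounded in $L^2$. So there is $f\in C_c(\mathbb G)$ with $\int f=0$ and
\[
\limsup\E\big|F_n-F_n'-(f/\gamma)(v_n)\big|\le\epsilon .
\]

Identify a real trigonometric polynomial $\phi$ of degree at most $2q$ and mean $\phi_0\in[0,2\pi)$ with $(\hat\phi(1),\dots,\hat\phi(2q),e^{-i\phi_0})\in\mathbb G$. The exponential in \eqref{eq:shift} is then $\gamma(v_n+\phi)/\gamma(v_n)$. So Lemma \ref{lem:shift} gives, uniformly for $|G|\le1$,
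\[
\E\Big[G(\tau_\phi(\cU_n))\frac{f(v_n)}{\gamma(v_n)}\Big]=\E\Big[G(\cU_n)\frac{f(v_n-\phi)}{\gamma(v_n)}\Big]+o(1).
\]
Average over $\phi$ with the uniform law $\varpi$ on a large box times the unit circle. In the limit, the right side is at most $\|f*\varpi\|_{L^1(\mathbb G)}$ in modulus. Since $\int f=0$, this is at most $\epsilon$ when the box is large enough.

Let $\phi$ and $\phi^*$ have law $\varpi$ and be independent of $\cX_n$ and $\cX_n'$, respectively. We have shown that the laws of $\tau_\phi(\cX_n)\cap E_1$ and $\tau_{\phi^*}(\cX_n')\cap E_1$ are within $5\epsilon$ for large $n$. Couple these two sets maximally, and then draw $(\cX_n,\phi)$ and $(\cX'_n,\phi^*)$ from their conditional laws. When the sets agree, $\cX_n\cap E=\tau(\cX_n')\cap E$ with $\tau=\tau_\phi^{-1}\circ\tau_{\phi^*}$. The function $n(\tau(x)-x)$ and its derivative are bounded in terms of $q$ and the box. \qed

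\subsection{Proof of Theorem \ref{thm:gen2}}

Dilation by $\lambda$ multiplies the masses \eqref{eq:M} by $\lambda^2$ and lowers $m(\nu)$ by $2\ln\lambda+o(1)$. The statement is therefore affine invariant. We may assume \eqref{eq:normal}, with $I$ and $J$ replaced by convergent sequences of intervals. Tightness follows from \eqref{eq:contig}.

For the CUE, Proposition \ref{prop:CUE} gives the assertion jointly with $(Z,d)$, where $Y$ is $Z$ minus its average over $I$. By Proposition \ref{prop:poly}, every limit law for $\cX_n$ is a total variation limit of this CUE law weighted by functions of $(Z,d)$. So the law of $Y$ is absolutely continuous with respect to the Gaussian one, and $M_{\pm Y}$ exist. Under each weighted law, $(G_+,G_-)$ keeps its distribution and stays independent of $Y$. This product structure passes to the limit. \qed

\subsection{Proof of Theorem \ref{thm:coupling}}

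Part (b) and the bound in (a) follow from Proposition \ref{prop:type} and Theorem \ref{thm:gen1}, with $\cX_\nu=\mathcal P/\nu$ and $\cX'_\nu=\mathcal S/\nu$. It remains to show that the distance stays bounded below on $[\nu,(1+\delta)\nu]$ for fixed $\delta>0$. The function
\[
\mathcal C(x,y)+2\ln|x-y|=\ln(x+\sqrt{xy}+y)+2\ln(\sqrt x+\sqrt y)
\]
has mixed derivative $-7/(24x^2)$ on the diagonal. So $\sigma^2\ne\sigma_0^2$ in the proof of Proposition \ref{prop:CLT} when $f$ is a narrow nonnegative bump in $(1,1+\delta)$. The corresponding linear statistic has different limit laws for the two processes. \qed

\subsection{Proof of Theorem \ref{thm:max}}

Let $\nu=\mu(s)$. We first consider $J=[\delta,1]$. Take a smooth probability density $g$ with compact support, and put $\psi_\ell(x)=g(\ell^{-1}\ln x)/(\ell x)$. Then $\int\psi_\ell=1$ and $\int x\psi_\ell^2=\Boh(1/\ell)$. Apply Theorem \ref{thm:gen2} on an interval containing $J$ and the support of $\psi_\ell$. Proposition \ref{prop:CLT} identifies the limiting field, and we obtain, jointly for the two signs,
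\[
\sup_J(\pm h_\nu)-m(\nu)\mp\int h_\nu\psi_\ell\longrightarrow G_\pm+\ln\big(c_*M_{\pm Y}(J)\big)\mp\int Y\psi_\ell .
\]
By Proposition \ref{prop:var}, the integral on the left has second moment $\Boh(1/\ell)$ for large $\nu$. So does the one on the right, because $\mathcal C(e^u,e^v)$ is an integrable function of $u-v$. Letting $\ell\to\infty$ gives
\begin{equation}\label{eq:window}
\sup_{[\delta,1]}(\pm h_\nu)-m(\nu)\longrightarrow G_\pm+\ln\big(c_*M_{\pm Y}([\delta,1])\big).
\end{equation}

To remove $\delta$, we show that for large $\nu$,
\begin{equation}\label{eq:shell}
\Prob\Big(\sup_{[1/2,1]}|h_\nu|>m(\nu)+y\Big)\le\frac C{y^2},\qquad1\le y\le\nu^2 .
\end{equation}
By Proposition \ref{prop:var}, the average of $h_\nu$ over $[\frac12,1]$ exceeds $y/2$ in modulus with probability $\Boh(y^{-2})$. It remains to consider the event $\sup|\bar h_\nu|>m(\nu)+y/2$, which depends only on the configuration in this interval.

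For the CUE, the corresponding event has probability at most $Ce^{-cy}$. This follows from Lemma \ref{lem:tail} and from the bound $\E e^{\int Z_n\psi}\le\E e^{\int Z\psi}$ for bounded real $\psi$. The latter holds because the convergence in the strong Szeg\H o theorem is monotone for positive symbols. Now \eqref{eq:contig} with $q=\lfloor y^{1/3}\rfloor$ gives \eqref{eq:shell}.

The function $h_\nu$ on $[2^{-j-1},2^{-j}]$ is a dilation of $h_{\nu_j}$ on $[\frac12,1]$, where $\nu_j=2^{-j}\nu$. When $\nu$ is large and $\nu_j\ge(\ln\nu)^{2/3}$, we have $m(\nu)-m(\nu_j)\ge j$ and $j\le\nu_j^2$. Fix $y_0>0$. By \eqref{eq:shell}, the probability that $|h_\nu|$ exceeds $m(\nu)-y_0$ on one of these intervals with $j\ge j_0$ is $\Boh(1/j_0)$.

On the remaining range, where $\mu(t)\le(\ln\nu)^{2/3}$, Markov's inequality and \eqref{eq:mu} show that $\sup|N-\mu|=o(\ln\nu)$ in probability. So the centered suprema over $[0,s]$ are tight. By \eqref{eq:window}, this forces $M_\pm<\infty$. Letting $\delta\to0$ in \eqref{eq:window} finishes the proof. \qed

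\subsection{Proof of Theorem \ref{thm:pearcey}}

We use the following lemma, which is proved in Appendix \ref{app:two}. A related result for the sine process is in \cite{HP}.

\begin{lemma}\label{lem:two}
Let $Z_n'$ be an independent copy of $Z_n$, let $J$ be an arc and let $\epsilon>0$. With probability tending to one, $\sup_J\pm(Z_n+Z_n')\ge(2\sqrt2-\epsilon)\ln n$ for both signs.
\end{lemma}

Let $I=[\frac12,\frac34]$. For $x\in I$, put $g_n(x)=2\pi(N^{\rm Pe}(t)-2nx)$, where $\mu^{\rm Pe}(t)=nx$. Then $\ln n\sim\frac43\ln t$. The main result of \cite{Ch} is the upper bound in the theorem. It implies that $\sup_I|g_n|\le(2\sqrt2+\epsilon)\ln n$ with probability tending to one.

On $I\cup(-I)$, the unfolded Pearcey process is of sine type by Proposition \ref{prop:type}. So is the union of $\cU_n$ on $I$ and the reflection of an independent copy on $-I$. Couple the two by Theorem \ref{thm:gen1}(b). When the coupling succeeds, all particles move by $\Boh(1/n)$. Up to an additive constant, the count in $[-x,x]$ for one process then lies between the counts for the other at $x\pm C/n$. Hence the oscillation of $g_n$ on $I$ is at least that of $Z_n+Z_n'$ on a slightly smaller interval, minus $\Boh(1)$.

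By Lemma \ref{lem:two}, the oscillation of $g_n$ is at least $(4\sqrt2-3\epsilon)\ln n$ with probability tending to one. Together with the upper bound, this gives $\sup_I(\pm g_n)/\ln n\to2\sqrt2$ in probability. The convergence is almost sure along a subsequence, and $\frac{2\sqrt2}{2\pi}\cdot\frac43=\frac{4\sqrt2}{3\pi}$. \qed

\appendix

\section{Proof of Lemma \ref{lem:tail}}\label{app:tail}

We combine the Pr\"ufer phases used in \cite{CMN} with a barrier argument for branching random walks \cite{Ma}.

\emph{A ballot estimate.} Let $V$ be a walk whose steps $\Delta_i$ are independent and centered, with variances bounded below and $\E e^{|\Delta_i|}$ bounded above. For $u\ge0$ and fixed $A\ge0$, let $\sigma$ be the first $i$ with $V_i<-u-Ai^{1/4}$. We claim that
\begin{equation}\label{eq:ballot}
\Prob(\sigma>j)\le C(1+u)j^{-1/2}.
\end{equation}
As in \cite{DSW}, positive correlation of increasing functions of the steps gives
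\[
c\sqrt j\,\Prob(\sigma>j)\le\E\big[(V_j)_+;\sigma>j\big]\le\E\big[V_j+u+Aj^{1/4};\sigma>j\big].
\]
The overshoot at time $\sigma$ is at most $\sigma^{1/4}+\sum_i(|\Delta_i|-i^{1/4})_+$. By optional stopping, the right side is at most
\[
u+C+C\,\E(\sigma\wedge j)^{1/4}\le u+C+C\sum_{1\le i<j}i^{-3/4}\Prob(\sigma>i).
\]
Since $\sum i^{-5/4}<\infty$, Gronwall's lemma gives \eqref{eq:ballot}.

\emph{Pr\"ufer phases.} Let $\gamma_k$, $k\geq0$, be independent and rotation invariant, with $|\gamma_k|^2\sim\mathrm{Beta}(1,k+1)$. Put
\[
\psi_0(\theta)=\theta,\qquad\psi_{k+1}(\theta)=\psi_k(\theta)+\theta-2\operatorname{Im}\ln(1-\gamma_ke^{i\psi_k(\theta)}).
\]
By \cite{KS,CMN}, each $\psi_k$ is increasing, and $W_k(\theta)=\psi_{k-1}(\theta)-k\theta$ is periodic with mean zero. The CUE eigenangles have the law of the points where $\psi_{n-1}$ equals an independent uniform angle modulo $2\pi$. Thus $|Z_n(x)-W_n(2\pi x)|\le2\pi$. By symmetry, it suffices to bound $\sup W_n$, and we may take $y\ge0$.

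For fixed $\theta$, the increments of $W_k(\theta)$ are independent, symmetric and bounded by $\pi$. They have variance $2/k+\Boh(k^{-2})$ and fourth moment $\Boh(k^{-2})$. Let $L=\lceil\ln n\rceil$, $k_j=\lceil ne^{j-L}\rceil$ and $w_j=W_{k_j}(\theta)$ for $0\le j\le L$. Then $w_0=0$ and $\E e^{w_j}\le Ce^j$. Under the probability $\tilde\Prob$ with density proportional to $e^{w_j}$, we have $2i-w_i=V_i+\Boh(1)$ for $i\le j$, with $V$ as in \eqref{eq:ballot}.

\emph{The barrier.} Put $f_j=\frac32\ln\frac{L+1}{L+1-j}$ and $b_j=2j-f_j+y$. Then $b_L=m(n)+y+\Boh(1)$. Suppose that $j$ is the first index with $\sup W_{k_j}>b_j$. By monotonicity of the phase, $W_{k_j}>b_j-2\pi$ at one of $k_j$ equally spaced points. This event therefore has probability at most
\[
k_j\,\Prob(w_i\le b_i\text{ for }i<j,\ w_j>b_j-2\pi)\le Ce^{f_j-y}\,\tilde\Prob(V_i\ge f_i-y-C\text{ for }i<j,\ V_j\le f_j-y+C).
\]
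Condition on the last step $\Delta_j$ and split the other steps into thirds. The first third stays above $-y-C$, which has probability at most $C(1+y)j^{-1/2}$. Since $f_j-f_{j-i}\le\frac32\ln(1+i)$, the reversed last third contributes $C(1+|\Delta_j|)j^{-1/2}$ by \eqref{eq:ballot}. Given both, the sum of the middle third must lie in an interval of length $C+|\Delta_j|$. By the Berry--Esseen theorem, this contributes $C(1+|\Delta_j|)j^{-1/2}$. Summing over $j$, we obtain
\[
\Prob(\sup W_n>b_L)\le C(1+y)e^{-y}\sum_{j=1}^L\Big(\frac1j+\frac1{L+1-j}\Big)^{3/2}\le C(1+y)e^{-y}. \qed
\]

\section{Proof of Lemma \ref{lem:two}}\label{app:two}

We use Kistler's multiscale second moment method \cite{Ki}, which was applied to the CUE in \cite{ABB}. Let $V=\pm(Z_n+Z_n')/\sqrt2$. Fix a large integer $K$ and a small $\delta>0$, and put $n_k=n^{k/K}$. Let $\sigma_k$ be the Fej\'er mean of $V$ with multiplier $(1-|j|/n_k)_+$. Put $V_k=\sigma_k-\sigma_{k-1}$ for $2\le k\le K-1$.

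Direct summation gives $\Var V_k(x)=\frac2K\ln n+\Boh(1)$, and $\operatorname{Cov}(V_k(x),V_l(y))=\Boh(1)$ for $k\ne l$. Summation by parts gives, for all $k$ and $l$,
\begin{equation}\label{eq:decor}
\operatorname{Cov}(V_k(x),V_l(y))=\Boh\big(1/(n_{k\vee l-1}|x-y|)\big).
\end{equation}

Fix a nonzero $g\in C_c^\infty(0,1)$ with $0\le g\le1$, and put
\[
F(x)=\prod_{k=2}^{K-1}g(V_k(x)-b),\qquad b=\frac{2(1-\delta)}K\ln n .
\]
By \cite{DE}, the vector $(V_k(x),V_k(y))_k$ has Gaussian moments up to an even order $p\sim n^{1/K}$. By Taylor's formula, its characteristic function is within $\Boh(2^{-p})$ of the Gaussian one on the ball of radius $n^{1/(3K)}$. Since $\hat g$ decays rapidly, $\E F(x)$ and $\E F(x)F(y)$ equal their Gaussian values up to $\Boh(n^{-A})$, for every $A$.

Put $\theta=(1-\delta)^2/K$. Then $\E F=n^{-(K-2)\theta+o(1)}$. If $|x-y|\ge n^{-1/(2K)}$, then \eqref{eq:decor} gives $\E F(x)F(y)=(1+o(1))(\E F)^2$. If $|x-y|\ge1/n_j$, drop the factors with $k\le j$ from $F(y)$. The remaining variables have covariance matrix $\frac2K(\ln n)I+\Boh(1)$, so
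\[
\E F(x)F(y)\le n^{(j-1)\theta+o(1)}(\E F)^2 .
\]
For $j=K-1$ this holds for all $x,y$. We need the case $j=1$ on a set of pairs of measure $\Boh(n^{-1/(2K)})$, and the case $j\ge2$ on a set of measure $\Boh(n^{-(j-1)/K})$. As $\theta<1/K$, these sets are negligible. So, for a closed arc $J'$ in the interior of $J$, the second moment of $\int_{J'}F$ is asymptotic to its squared mean.

With probability tending to one, some $x\in J'$ therefore satisfies $\sigma_{K-1}(x)-\sigma_1(x)\ge(K-2)b$. Bernstein's inequality reduces $\sup|\sigma_1|$ to $\Boh(n_1)$ points. Gaussian moments of order about $K^{-1}\ln n$ then show that $\sup|\sigma_1|\le CK^{-1}\ln n$ with probability tending to one, for an absolute constant $C$.

Finally, the Fej\'er kernel is a probability density with mass $\Boh(1/n_{K-1})$ outside a fixed neighbourhood of $0$. By Lemma \ref{lem:tail}, $\sigma_{K-1}(x)\le\sup_JV+o(1)$ in probability. Taking $K$ large and $\delta$ small gives the lemma. \qed

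\end{document}
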